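\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newtheorem*{theorem}{Theorem}

\begin{document}

\title[Bergman kernel in dimension one]{The Bergman kernel in
  dimension one: a boundary formula and zeroes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that the Bergman kernel of a plane domain is zero-free
  if and only if the domain is conformally equivalent to a disc
  with a closed polar set removed. This settles Lu Qi-Keng's
  problem for infinitely connected plane domains. Among Riemann
  surfaces of finite genus, the only further examples come from
  tori.
\end{abstract}

\maketitle

\section{Introduction}
This paper does two things. It shows that the Bergman kernel of a
plane domain, however rough the boundary, is asymptotically a
multiple of the derivative of a positive harmonic function when
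one variable runs through suitable points near the boundary. It
then uses this formula to determine all plane domains whose
kernels are zero-free.

The question of when the Bergman kernel has zeroes goes back to
Lu Qi-Keng \cite{Lu}. In higher dimensions zeroes are generic
\cite{Boas1996}, they occur on convex domains \cite{BFS}, and
explicit formulas continue to decide the question for special
families \cite{DengFu, Fu}. In dimension one, Skwarczy\'nski
\cite{Skwarczynski} found zeroes on some annuli, Rosenthal
\cite{Rosenthal} on all nondegenerate annuli, and Suita and
Yamada \cite{SuitaYamada} on the interior of every compact
bordered Riemann surface other than the disc. Finding a necessary
and sufficient condition for infinitely connected plane domains
is one of the open problems in Boas's survey \cite{Boas2000}, and
we know of no earlier solution. Exhausting the domain by finitely
connected ones does not decide the matter, because the zeroes may
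escape to the boundary. We will prove the following.

\begin{theorem}
  The Bergman kernel of a domain in~\(\C\) is zero-free if and
  only if the domain is conformally equivalent to the unit disc
  minus a relatively closed, possibly empty, polar set.

  More generally, the Bergman kernel of a Riemann surface of
  finite genus is zero-free if and only if the surface is
  conformally equivalent to the complement of a closed polar set
  in the unit disc or in a compact surface of genus one.
\end{theorem}

For instance, the kernel has zeroes on the complement of every
Cantor set of positive logarithmic capacity. It also has zeroes
on the unit disc minus any sequence of disjoint closed discs that
accumulate only at the unit circle.

The method loosely resembles that of Boas, Fu, and Straube
\cite{BFS}. They regard a weight as the volume of a fiber, move
between dimensions by inflating fibers and by integrating over
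them, and thereby identify the kernel on a slice with a simpler
function whose zeroes are visible. Their identities need a
symmetry that a general plane domain lacks.
Our fibers are built from the Green function, and
our slice lies at the boundary. The idea of moving one variable
to the boundary is that of Suita and Yamada, who had a smooth
border at their disposal. Quotients of Green functions go back to
Martin \cite{Martin}, and the weighted equation that they satisfy
is familiar from Doob's \(h\)-transform \cite{Doob}.

\section{A boundary formula for the Bergman kernel}
\label{sec:formula}
Let \(X\) be a compact Riemann surface; for plane domains,
\(X\)~is the Riemann sphere. Gradients and areas refer to a fixed
smooth conformal metric. The Bergman kernel
\(K(z,w)\,dz\,d\bar w\) of a domain \(\Omega\subset X\) is the
reproducing kernel of the square-integrable holomorphic
\(1\)-forms. We write \(K(\cdot,w)\) for the form \(K(z,w)\,dz\),
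which a change of coordinate at~\(w\) multiplies by a nonzero
constant.

Put \(E=X\setminus\Omega\). We call \(\Omega\) \emph{reduced} if
\(E\)~is nonempty and no nonempty relatively open subset of~\(E\)
is polar. A reduced domain has a Green function \(G(z,w)>0\),
with singularity \(-\log|z-w|\), and harmonic
measures~\(\omega_y\), \(y\in\Omega\). We use the following
standard facts \cite{AhlforsSario, ArmitageGardiner, Ransford}.
\begin{itemize}
\item Polar sets have length zero and harmonic measure zero, and
  closed polar sets do not separate. A polar part of the boundary
  may be ignored in the maximum principle for bounded functions.
  The irregular points of \(\partial\Omega\) form a polar set.
\item The function \(G(\cdot,y)\) is bounded outside each
  neighborhood of~\(y\). It extends to a nonnegative function
  on~\(X\), subharmonic away from~\(y\), with Laplacian
  \(2\pi(\omega_y-\delta_y)\). The extension is positive at
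  irregular boundary points. At all other points of~\(E\) it is
  zero and continuous.
\item The Green functions~\(G_k\) of an exhaustion of~\(\Omega\)
  by smoothly bounded domains~\(\Omega_k\) increase to~\(G\).
\item Schiffer's formula \cite{Schiffer, Suita} holds:
\begin{equation}
\label{schiffer}
  K(z,w)=-\frac{2}{\pi}\,
  \frac{\partial^2G(z,w)}{\partial z\,\partial\bar w},
  \qquad z\ne w.
\end{equation}
\end{itemize}

The boundary formula is the following statement. \emph{Let
  \(\Omega\) be reduced, and let \(B\subset X\) be an open set
  that meets~\(E\), with \(\partial B\subset\Omega\) and
  \(\Omega\setminus\overline B\ne\emptyset\). Then there are
  points \(w_j\in B\cap\Omega\), nonzero constants~\(c_j\), and a
  probability measure~\(\sigma\) on \(\partial B\) such that}
\begin{equation}
\label{boundary}
  \lim_{j\to\infty}c_jK(\cdot,w_j)=\partial u,
  \qquad\text{where}\quad
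  u(z)=\int_{\partial B}G(z,y)\,d\sigma(y),
\end{equation}
\emph{locally uniformly on \(\Omega\setminus\overline B\).}

For example, the kernel of the upper half-plane is
\(-\pi^{-1}(z-\bar w)^{-2}\). At \(w=0\) this is a multiple of
the \(z\)-derivative of the Poisson kernel
\(\operatorname{Im}(-1/z)\). The point of~\eqref{boundary} is
that, with no assumption on the boundary, the complex-valued
function \(\partial G/\partial\bar w\) in~\eqref{schiffer} can
still be replaced by a positive one.

For the proof, put \(F=B\cap E\), a compact set, and choose a
smoothly bounded open set~\(U\) with
\(F\subset U\subset\overline U\subset B\). Fix a point
\(o\in\Omega\setminus\overline B\), and set
\begin{equation*}
  g(w)=G(o,w),\qquad q_z(w)=\frac{G(z,w)}{g(w)}
\end{equation*}
for \(z\in\Omega\setminus\overline B\) and \(w\in B\cap\Omega\).
We will find points at which \(g\nabla q_z\) is negligible in
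comparison with~\(\nabla g\), by showing that one integral
converges while another diverges.

\subsection{Inflation}
The convergent integral is
\begin{equation}
\label{inflation}
  \int_{U\cap\Omega}g\,|\nabla q_z|^2\,dA
  \le\frac12\int_{\partial U}
  \frac{\partial(gq_z^2)}{\partial n}\,ds,
\end{equation}
where \(n\)~is the outer normal. Since \(\partial U\) is a
compact subset of \(B\cap\Omega\), the right-hand side is a
continuous function of \(z\in\Omega\setminus\overline B\).

To see where this comes from, inflate each point~\(w\) to a
sphere of radius \(g(w)\) in~\(\R^3\). The fiber has area
\(4\pi g^2\), and \(\operatorname{div}(g^2\nabla q_z)=0\), so
\(q_z\)~is harmonic on the resulting four-dimensional warped
product. The function \(1/g\) is harmonic there too, and it plays
the part of the Newtonian kernel. Green's identity for \(q_z^2\)
and \(1/g\), integrated over the spheres, leads
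to~\eqref{inflation}.

The verification can be done downstairs. Take \(k\) so large that
\(\Omega_k\) contains \(z\), \(o\), and~\(\partial U\). Put
\(g_k=G_k(o,\cdot)\) and \(q=G_k(z,\cdot)/g_k\). Since \(g_k\)
and \(g_kq\) are harmonic on \(U\cap\Omega_k\), we have
\begin{equation*}
  \Delta(g_kq^2)=2g_k|\nabla q|^2.
\end{equation*}
By Hopf's lemma, \(q\)~is smooth up to \(U\cap\partial\Omega_k\).
The nonnegative function \(g_kq^2\) vanishes there, so its outer
normal derivative is at most zero. The divergence theorem now
gives~\eqref{inflation} for~\(\Omega_k\). As \(k\to\infty\), the
Green functions converge with their derivatives on compact
subsets of \(B\cap\Omega\), and Fatou's lemma
gives~\eqref{inflation} for~\(\Omega\).

\subsection{Deflation}
The divergent integral is
\begin{equation}
\label{deflation}
  \int_{U\cap\Omega}\frac{|\nabla g|^2}{g}\,dA=\infty.
\end{equation}
The reason is that all the low level sets of~\(g\) in~\(U\) carry
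the same flux. Integrating over these fibers leaves a constant
weight on an interval \((0,t_0)\), against which \(1/t\) is not
integrable.

The level sets need not be compact, so we argue in the Sobolev
space \(H^1_0(\Omega)\). For \(t>0\), the function
\(\min(g_k,t)\), extended by zero, belongs to this space and has
Dirichlet integral \(2\pi t\). These functions increase to
\(\min(g,t)\), so weak compactness shows that
\begin{equation}
\label{sobolev}
  \min(g,t)\in H^1_0(\Omega)\qquad\text{for every } t>0.
\end{equation}
In particular, \(\nabla g\) is square-integrable on
\(U\cap\Omega\). As \(g\)~is harmonic there, \(\nabla g\) is
orthogonal to the gradient of every element of
\(H^1_0(U\cap\Omega)\).

Choose \(\chi\in C_c^\infty(U)\) with \(0\le\chi\le1\) and
\(\chi=1\) near~\(F\). Let \(t_0>0\) be the minimum of~\(g\) on
the support of~\(\nabla\chi\). Testing against
\(\chi\min(g,t)\) gives, for \(0<t<t_0\),
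\begin{equation*}
  \int_{\Omega\cap\{g<t\}}\chi\,|\nabla g|^2\,dA=ct,
  \qquad c=-\int_\Omega\nabla g\cdot\nabla\chi\,dA.
\end{equation*}
Because \(\Omega\) is reduced, \(F\)~is not polar, and hence
neither is its boundary. Thus \(F\) contains a regular point
of~\(\partial\Omega\). Near that point \(g<t\) and \(\chi=1\),
and \(g\)~is not constant, so \(c>0\). The integral
in~\eqref{deflation} is therefore at least
\(c\int_0^{t_0}dt/t=\infty\).

\subsection{Passage to the limit}
Let \(Q_j\) be an increasing sequence of compact sets whose
interiors exhaust \(\Omega\setminus\overline B\).
Integrate~\eqref{inflation} over \(z\in Q_j\), and compare the
result with~\eqref{deflation}. There must be a point
\(w_j\in U\cap\Omega\) at which
\begin{equation}
\label{choice}
  g(w_j)^2\int_{Q_j}|\nabla q_z(w_j)|^2\,dA(z)
  <\frac1{j^2}\,|\nabla g(w_j)|^2.
\end{equation}
In particular, \(\nabla g(w_j)\ne0\). Differentiating
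\(G(z,w)=g(w)q_z(w)\) in a coordinate at~\(w_j\) gives
\begin{equation}
\label{difference}
  \frac{\partial_{\bar w}G(z,w_j)}{\partial_{\bar w}g(w_j)}
  -q_z(w_j)
  =g(w_j)\,
  \frac{\partial_{\bar w}q_z(w_j)}{\partial_{\bar w}g(w_j)}.
\end{equation}
The left-hand side is harmonic in~\(z\). Since \(g\) and~\(q_z\)
are real, \eqref{choice}~says that its norm in \(L^2(Q_j)\) is
less than \(1/j\). So it tends to zero locally uniformly on
\(\Omega\setminus\overline B\), together with its derivatives.

It remains to find the limit of \(q_z(w_j)\). The function
\(G(z,\cdot)\) is bounded and harmonic on \(B\cap\Omega\), and it
tends to zero at regular points of~\(\partial\Omega\). Hence
\begin{equation*}
  q_z(w_j)=\int_{\partial B}G(z,y)\,d\sigma_j(y),
\end{equation*}
where \(\sigma_j\) is the harmonic measure of \(B\cap\Omega\)
at~\(w_j\), restricted to~\(\partial B\) and divided
by~\(g(w_j)\). Setting \(z=o\) shows that
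\(\int g\,d\sigma_j=1\). The function~\(g\) is continuous and
positive on~\(\partial B\), so a subsequence of the~\(\sigma_j\)
converges weakly to a positive multiple of a probability
measure~\(\sigma\). Applying \(\partial/\partial z\)
to~\eqref{difference} and using~\eqref{schiffer} now
proves~\eqref{boundary}.

\section{Existence of zeroes}
We now prove the theorem. After a reduction to reduced domains
with infinitely many complementary components, there are two
cases, according to whether or not every boundary point is
regular. Both rest on the same observation. If \(K\)~is
zero-free, then moving~\(w\) along a path shows that \emph{all
  nonzero multiples of the forms \(K(\cdot,w)\) are homotopic
  through nowhere vanishing forms of type \((1,0)\)}. The
limits~\eqref{boundary} for different sets~\(B\) will turn out to
be incompatible with this.

\subsection{Polar sets and finite connectivity}
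Square-integrable holomorphic \(1\)-forms extend across closed
polar sets \cite{Carleson}, so removing such a set merely
restricts the kernel. The disc and the tori have zero-free
kernels, and this proves the sufficiency of the conditions in the
theorem. A torus minus a closed polar set is not planar: a set of
length zero misses almost every translate of each of two closed
geodesics that cross once. It therefore suffices to prove
necessity in the second statement of the theorem.

Let \(R\) be a surface of finite genus with zero-free kernel. It
is conformally equivalent to a domain in a compact surface~\(X\)
\cite{Bochner}. Let \(P\) be the set of points of
\(X\setminus R\) near which \(X\setminus R\) is polar. Then
\(P\)~is polar, and \(\Omega=R\cup P\) is a domain that is either
reduced or equal to~\(X\). We must show that \(\Omega\) is a disc
or a torus.

The kernel~\(K\) of~\(\Omega\) is still zero-free. Indeed,
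\(K(a,a)>0\) for every \(a\in\Omega\). If \(X\) has positive
genus, this holds because its holomorphic forms have no common
zero. If \(X\) is the sphere, arrange that \(a=0\) and
\(\infty\in\Omega\), and divide a nonzero square-integrable form
by a suitable power of~\(z\). Now a zero of~\(K\) would lie on a
curve \(s\mapsto(\alpha(s),\beta(s))\) of zeroes, with
\(\alpha\)~holomorphic and \(\beta\)~antiholomorphic. Neither map
can be constant, since \(K\)~is positive on the diagonal. As
\(P\) has area zero, \(\alpha(s)\) and \(\beta(s)\) would both
lie in~\(R\) for almost every~\(s\), which is impossible.

If \(\Omega=X\), then \(X\) carries a holomorphic form without
zeroes, so \(X\)~is a torus. Suppose next that \(\Omega\) is
reduced and that \(E\) has finitely many components. Then
\(\Omega\) has finite topological type. It has no punctures,
since the inclusion in~\(X\) would extend across a puncture and
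produce an isolated point of~\(E\). Thus \(\Omega\) is the
interior of a compact bordered surface, and by the theorem of
Suita and Yamada \cite{SuitaYamada} quoted in the introduction,
it is a disc.

From now on we assume that \(\Omega\) is reduced, that \(E\) has
infinitely many components, and that \(K\)~is zero-free. We will
reach a contradiction.

\subsection{Regular boundaries}
Suppose that every point of \(\partial\Omega\) is regular.
Split~\(E\) into three disjoint nonempty compact sets \(F_1\),
\(F_2\), \(F_3\), and choose neighborhoods \(V_i\) of~\(F_i\)
with disjoint closures. Let \(Q\subset\Omega\) be a compact
connected set containing the three boundaries~\(\partial V_i\).

Apply~\eqref{boundary} with \(B=V_{i+1}\), the index being read
modulo~\(3\), and call the resulting function~\(u_i\). It is
positive and harmonic near \(\overline V_i\setminus F_i\). By
regularity and Harnack's inequality in~\(y\), the function
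\(G(z,y)\) tends to zero uniformly for \(y\in\partial V_{i+1}\)
as \(z\to F_i\). So \(u_i\), extended by zero on~\(F_i\), is
continuous on~\(\overline V_i\). Choose a regular value~\(t_i\)
of \(u_i|_{V_i\cap\Omega}\) such that
\begin{equation*}
  0<t_i<\min_{Q\cap\overline V_i}u_i,
\end{equation*}
and put \(W_i=\{z\in V_i:u_i(z)<t_i\}\).

Let \(S\) be the component of
\(X\setminus(W_1\cup W_2\cup W_3)\) that contains~\(Q\). This is
a compact, smoothly bordered surface in~\(\Omega\). It contains
\(\partial V_i\) in its interior and omits~\(F_i\), so it has a
boundary curve in each~\(V_i\). Its Euler characteristic is
therefore at most~\(-1\).

Let \(\gamma\) be a boundary curve of~\(S\) in~\(V_i\). Since
\(u_i\)~is real, is constant on~\(\gamma\), and has no critical
point there, the function \(\partial u_i(\gamma')\) is purely
imaginary and never zero. Its winding number is zero.
By~\eqref{boundary}, the winding number of
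\(K(\cdot,w)(\gamma')\) is zero for some~\(w\), and by homotopy
it is zero for every~\(w\). On the other hand, for a nowhere
vanishing form on~\(S\), the sum of these winding numbers over
the boundary curves equals the Euler characteristic of~\(S\), by
the Poincar\'e--Hopf theorem. This is a contradiction.

\subsection{Irregular boundary points}
Suppose finally that \(\partial\Omega\) has an irregular point.
Finitely many level curves can then no longer be used to
enclose~\(E\). Instead, we magnify a neighborhood of the point
until \(E\) is almost invisible. Formula~\eqref{boundary} will
produce approximations to both \(ds/s\) and \(ds/(s-1)\), and
these forms wind differently around the circle \(|s|=1/2\).

Take a coordinate~\(z\), with range \(|z|<2\), centered at the
irregular point. Let \(g=G(\cdot,o)\), where the pole~\(o\) lies
outside this chart, and extend~\(g\) subharmonically
across~\(E\). Then \(g(0)>0\). For \(|z|<1\), the function~\(g\)
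is the sum of a harmonic function and a potential
\(\int\log|z-x|\,d\mu(x)\), where \(\mu\) is a finite positive
measure on the unit disc. Put
\begin{equation*}
  \eta(r)=r+\int\min(1,r/|x|)\,d\mu(x),\qquad 0<r<1.
\end{equation*}
Since \(g(0)\) is finite, \(\log(1/|x|)\) is \(\mu\)-integrable.
Also \(\min(1,r/|x|)\log(1/r)\le1+\log(1/|x|)\). Dominated
convergence gives
\begin{equation}
\label{eta}
  \lim_{r\to0}\eta(r)\log(1/r)=0.
\end{equation}

\subsubsection*{Small circles}
Let \(0<\delta<\min(1,g(0))\). We claim that \emph{for all
  small~\(r\), every point~\(p\) with \(|p|\le r\) is the center
  of a circle of radius less than \(\delta r\) that lies
  in~\(\Omega\) and on which \(g\ge g(0)-\delta\).}

If \(|z-p|=t<\delta r\), then \(|z|\le2r\), and so
\begin{equation*}
  g(0)-g(z)\le Cr+\int_{|x|>4r}\frac{4r}{|x|}\,d\mu(x)
  +\int_{|x|\le4r}
  \log^+\frac{4r}{\bigl||x-p|-t\bigr|}\,d\mu(x).
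\end{equation*}
The mean of the right-hand side over \(t\in(0,\delta r)\) is at
most \(C_\delta\,\eta(r)\). For small~\(r\), the right-hand side
is therefore at most~\(\delta\) on a set of radii of positive
measure. The corresponding circles can meet~\(E\) only where
\(g>0\), that is, at irregular points. Those points form a set of
length zero, so almost all of these circles miss~\(E\). This
proves the claim.

As \(\Omega\) is reduced, \(0\)~is not an isolated point
of~\(E\). By the claim, we can choose, for all large~\(n\),
points \(\zeta_n\in E\setminus\{0\}\) with
\(r_n=|\zeta_n|\to0\), and discs \(B_n^0\) and~\(B_n^1\) centered
at \(0\) and~\(\zeta_n\), with radii less than \(r_n/n\), such
that
\begin{equation}
\label{circles}
  \partial B_n^\ell\subset\Omega
  \quad\text{and}\quad
  g\ge g(0)-1/n\ \text{ on }\partial B_n^\ell
  \qquad(\ell=0,1).
\end{equation}
Both discs meet~\(E\). Let \(\sigma_n^\ell\) and~\(u_n^\ell\) be
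the measure and the function that~\eqref{boundary} provides for
\(B=B_n^\ell\). We extend \(u_n^\ell\) across~\(E\) by using the
extension of~\(G\).

\subsubsection*{Harmonic measure}
The probability measures
\(\tau_n^\ell=\int\omega_y\,d\sigma_n^\ell(y)\) put little mass
near~\(0\):
\begin{equation}
\label{mass}
  \lim_{n\to\infty}\int_{|x|<1}
  \min(1,r_n/|x|)\,d\tau_n^\ell(x)=0.
\end{equation}
To prove this, write \(D_\rho=\{|z|<\rho\}\). By the claim, there
are arbitrarily small~\(\rho\) with
\(\partial D_\rho\subset\Omega\). For such a~\(\rho\), let
\(m(\rho)\) be the maximum of~\(g\) on~\(\overline D_\rho\). If
\(\varepsilon<\rho\) and \(y\in\Omega\cap D_\rho\), then
\begin{equation*}
  \omega_y(D_\varepsilon)\le1-\frac{g(y)}{m(\rho)}
  +\max_{|z|=\rho}\omega_z(D_\varepsilon).
\end{equation*}
Indeed, both sides are bounded harmonic functions of~\(y\), the
inequality holds on \(\partial D_\rho\), and the right-hand side
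has limit at least~\(1\) at regular points of~\(\partial\Omega\).
The last term tends to zero with~\(\varepsilon\), since a point
has harmonic measure zero. In view of~\eqref{circles},
\begin{equation*}
  \lim_{\varepsilon\to0}\,\limsup_{n\to\infty}
  \tau_n^\ell(D_\varepsilon)\le1-\frac{g(0)}{m(\rho)}.
\end{equation*}
By upper semicontinuity, \(m(\rho)\to g(0)\) as \(\rho\to0\), so
the left-hand side is zero. The integral in~\eqref{mass} is at
most \(\tau_n^\ell(D_\varepsilon)+r_n/\varepsilon\),
and~\eqref{mass} follows.

\subsubsection*{Magnification}
Fix one \(\rho<1\) with \(\partial D_\rho\subset\Omega\). By
Harnack's inequality, \(G(z,y)\) is bounded for \(|z|=\rho\) and
\(y\in\Omega\cap D_{\rho/2}\). Apply the Poisson--Jensen formula
to \(G(\cdot,y)\) on~\(D_\rho\), and integrate in~\(y\). For
large~\(n\) and \(|z|<\rho/2\) we obtain
\begin{multline}
\label{riesz}
  u_n^\ell(z)=-\int\log|z-y|\,d\sigma_n^\ell(y)\\
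  +\int_{D_\rho}\log|z-x|\,d\tau_n^\ell(x)+e_n^\ell(z),
\end{multline}
where the functions \(e_n^\ell\) are harmonic and uniformly
bounded on~\(D_{\rho/2}\).

Substitute \(z=\zeta_ns\), and consider the annuli
\begin{equation*}
  A=\{1/3<|s|<2/3\},\qquad A'=\{1/4<|s|<3/4\}.
\end{equation*}
Put \(f_n(s)=g(\zeta_ns)\) and
\(v_n^\ell(s)=u_n^\ell(\zeta_ns)\), and let
\(A_n=\{s\in A:\zeta_ns\in\Omega\}\). For large~\(n\), these
functions are nonnegative and subharmonic on~\(A'\), and they are
harmonic on~\(A_n\). We estimate their gradients by means of the
elementary inequality
\begin{equation*}
  \int_{A'}\frac{dA(s)}{|s-x/\zeta_n|}\le C\min(1,r_n/|x|).
\end{equation*}
For \(f_n\) we have
\begin{equation}
\label{f}
  f_n\le C,\qquad
  \int_{A'}|\nabla f_n|\,dA\le C\eta(r_n),\qquad
  f_n\to g(0)\ \text{ in }L^1(A'),
\end{equation}
where the last assertion follows from upper semicontinuity and
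the sub-mean-value property of~\(g\). In~\eqref{riesz}, the
points \(y/\zeta_n\) lie within \(1/n\) of~\(\ell\). Together
with~\eqref{mass}, this gives
\begin{equation}
\label{v}
  v_n^\ell\le\log(1/r_n)+C,\qquad
  -2\,\frac{\partial v_n^\ell}{\partial s}\to\frac1{s-\ell}
  \ \text{ in }L^1(A').
\end{equation}

Let \(v\) be any one of these functions, and fix a nonnegative
\(\psi\in C_c^\infty(A')\) equal to~\(1\) on~\(A\). The
function~\(v^2\) is subharmonic on~\(A'\), and its Laplacian
on~\(A_n\) is \(2|\nabla v|^2\). Hence
\begin{equation*}
  \int_{A_n}|\nabla v|^2\,dA
  \le\frac12\int_{A'}v^2\Delta\psi\,dA
  =-\int_{A'}v\,\nabla v\cdot\nabla\psi\,dA.
\end{equation*}
From \eqref{f} and~\eqref{v} we conclude that
\begin{equation}
\label{energy}
  \int_{A_n}|\nabla f_n|^2\,dA\le C\eta(r_n),\qquad
  \int_{A_n}|\nabla v_n^\ell|^2\,dA\le C\log(1/r_n).
\end{equation}

\subsubsection*{A square root}
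Convergence in~\(L^1\) does not control winding numbers, so we
express the homotopy condition in another way. For
\(w,w'\in\Omega\), the function \(K(\cdot,w)/K(\cdot,w')\) is
homotopic to a constant through zero-free functions, and so it
has a holomorphic logarithm. The product
\(K(\cdot,w)K(\cdot,w')\) is therefore the square of a
holomorphic form on~\(\Omega\). Fix~\(n\), and let \(w\)
and~\(w'\) run through the sequences that~\eqref{boundary}
provides for \(B_n^0\) and~\(B_n^1\). By Montel's theorem, there
is a holomorphic function~\(h_n\) on~\(A_n\) such that
\begin{equation*}
  h_n^2=4\,\frac{\partial v_n^0}{\partial s}\,
  \frac{\partial v_n^1}{\partial s}.
\end{equation*}
Since \(|h_n|^2=|\nabla v_n^0|\,|\nabla v_n^1|\), it follows from
\eqref{v} and~\eqref{energy} that
\begin{equation*}
  \int_{A_n}|h_n|\,dA\le C,\qquad
  \int_{A_n}|h_n|^2\,dA\le C\log(1/r_n).
\end{equation*}

Define \(H_n=f_nh_n\) on~\(A_n\) and \(H_n=0\) on
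\(A\setminus A_n\). These functions are bounded in \(L^1(A)\). If
\(\varphi\in C_c^\infty(A)\), then
\(\varphi f_n\in H^1_0(A_n)\) by~\eqref{sobolev}. As \(h_n\)~is
holomorphic and square-integrable,
\begin{equation*}
  \int_{A_n}h_n\,
  \frac{\partial(\varphi f_n)}{\partial\bar s}\,dA=0.
\end{equation*}
Thus the distribution \(\partial H_n/\partial\bar s\) on the
whole annulus~\(A\) is the function equal to
\(h_n\,\partial f_n/\partial\bar s\) on~\(A_n\) and to zero
elsewhere. By the Cauchy--Schwarz inequality, \eqref{energy},
and~\eqref{eta},
\begin{equation*}
  \int_A\left|\frac{\partial H_n}{\partial\bar s}\right|dA
  \le C\bigl(\eta(r_n)\log(1/r_n)\bigr)^{1/2}\longrightarrow0.
\end{equation*}
The Cauchy transform of \(\partial H_n/\partial\bar s\) then
tends to zero in \(L^1(A)\). Subtracting it from~\(H_n\) leaves a
sequence of holomorphic functions that is bounded in \(L^1(A)\).
Hence a subsequence of the~\(H_n\) converges almost everywhere to
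a function~\(H\) holomorphic on~\(A\).

Since \(g=0\) almost everywhere on~\(E\), the identity
\begin{equation*}
  H_n^2=4f_n^2\,\frac{\partial v_n^0}{\partial s}\,
  \frac{\partial v_n^1}{\partial s}
\end{equation*}
holds almost everywhere on~\(A\). Passing to a further
subsequence in \eqref{f} and~\eqref{v}, we find that
\begin{equation*}
  H(s)^2=\frac{g(0)^2}{s(s-1)},\qquad s\in A.
\end{equation*}
Because \(g(0)>0\), the right-hand side has winding number~\(-1\)
along the circle \(|s|=1/2\), so it is not the square of a
holomorphic function on~\(A\). This contradiction completes the
proof of the theorem.

\section{Remarks}
\begin{enumerate}
\item Guan and Zhou \cite{GuanZhou} proved that equality holds in
  Suita's inequality \(c_\beta(z)^2\le\pi K(z,z)\), where
  \(c_\beta\)~is the logarithmic capacity of a surface with a
  Green function, exactly on discs with a closed polar set
  removed. For such plane domains, zero-freeness of the kernel is
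  therefore equivalent to equality in Suita's inequality.

\item The deflation principle of \cite{BFS} carries the theorem
  to higher dimensions. Let \(D\subset\C^{1+m}\) be a domain that
  projects onto a plane domain~\(\Omega\), and suppose that its
  fibers are balanced and all have the same finite volume~\(V\).
  The holomorphic functions invariant under rotation of the
  fibers are the functions of the base variable, and so
  \(K_D((z,0),(w,0))=K_\Omega(z,w)/V\). Thus \(K_D\) has zeroes
  unless \(\Omega\) is conformally a disc minus a closed polar
  set.

\item We have not decided whether a Riemann surface of infinite
  genus can have a zero-free Bergman kernel. Such a surface need
  not have a Green function, so a different argument would be
  required.
\end{enumerate}

\end{document}
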